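\documentclass[leqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cdim}{Cdim}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Self-similar spaces that attain their conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact metric space that is self-similar in a two-sided quasisymmetric sense is quasisymmetric to an Ahlfors regular space of the same Hausdorff dimension. Hence the attainment problems for the conformal Hausdorff, Assouad and Ahlfors regular dimensions are equivalent for such spaces. These include the Sierpi\'nski carpet, the Menger sponge, hyperbolic Julia sets and boundaries of hyperbolic groups. In particular, the rigidity theorems of Bonk--Kleiner hold without their assumption of Ahlfors regularity. For one-sided self-similarity we show that the equivalence fails, but that the three dimensions still agree. This removes the connectivity hypothesis from a theorem of Eriksson-Bique. One step of the proof uses a stopping condition like one of Romney.
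\end{abstract}

\maketitle

\section{Introduction}

Quasisymmetric mappings can change Hausdorff dimension, and the \textit{conformal dimension} $\Cdim X$ records how low it can go: it is the infimum of $\dim_H Y$ over all quasisymmetric images $Y$ of $X$. The idea goes back to Pansu \cite{Pan:89}, and \cite{MT:10} is a general reference. Two variants are in common use. One obtains $\Cdim_A X$ by using Assouad dimension instead, and $\Cdim_{AR} X$ by allowing only Ahlfors regular spaces $Y$. Always $\Cdim X\le \Cdim_A X\le \Cdim_{AR} X$.

Each variant has an \textit{attainment problem}, which asks whether the infimum is a minimum. For $\Cdim$, this asks whether $X$ is quasisymmetric to a space that is minimal for conformal dimension. The main known results, however, concern $\Cdim_{AR}$. Bonk--Kleiner \cite{BK:05} proved that a hyperbolic group boundary that attains $\Cdim_{AR}>1$ is quasisymmetric to a Loewner space, and that the conclusion of Cannon's conjecture follows if the boundary is a $2$-sphere. Non-attainment of $\Cdim_{AR}$ has been proved for certain Laakso-type spaces \cite{AER:26} and for Cartesian powers of the Sierpi\'nski carpet \cite{AE:26}. For the carpet itself, the problem has been posed both for $\Cdim_{AR}$ \cite[Problem 6.2]{BK:05} and for $\Cdim$ \cite[Section 1.1]{BHL:25}.

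Answering a question of Murugan, Eriksson-Bique \cite{EB:24} proved that the three dimensions agree for compact quasi-self-similar spaces that are arcwise connected. His theorem compares only the infima. It leaves open whether the attainment problems agree, since a metric of least Hausdorff dimension need not be regular, or even have finite Hausdorff measure.

In this paper we settle that problem. We call a metric space \textit{standard} if it is compact, doubling and uniformly perfect and has more than one point. Among compact spaces with more than one point, these are exactly the ones with $\Cdim_{AR}X<\infty$ \cite[Chapter 14]{Hei:01}. We consider two forms of self-similarity, each with a fixed control function $\eta_0$ and constant $\delta\in(0,1)$.
\begin{itemize}
\item[(S1)] Every ball $B(x,r)$ with $r\le\diam X$ has an $\eta_0$-quasisymmetric embedding into $X$ whose image has diameter at least $\delta\diam X$.
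\item[(S2)] There are open sets $U_1,\dots,U_m$ such that every ball of radius $\delta\diam X$ lies in one of them, and each $U_i$ has an $\eta_0$-quasisymmetric embedding into each ball $B(x,r)$, $r\le \diam X$, whose image has diameter at least $\delta r$.
\end{itemize}
Condition (S1) is a weak form of the usual quasi-self-similarity: small pieces reappear at the top scale. Condition (S2) says that large pieces reappear at every scale and location. Both hold for the Sierpi\'nski carpet, the Menger sponge, Julia sets of hyperbolic rational maps and boundaries of non-elementary hyperbolic groups (Lemma \ref{lemm:examples}). Both pass to quasisymmetric images (Lemma \ref{lemm:invariance}).

\begin{thm}\label{thm:main}
Every standard space $X$ satisfying (S1) and (S2) is quasisymmetric to an Ahlfors regular space of dimension $\dim_H X$. In particular, if $X$ attains one of $\Cdim X$, $\Cdim_A X$ and $\Cdim_{AR}X$, then it attains all three.
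\end{thm}

When attainment fails, the infimum cannot even be approached with bounded distortion:

\begin{thm}\label{thm:gap}
Let $X$ be a standard space satisfying (S1) and (S2), and suppose that $Q=\Cdim_{AR}X$ is positive and is not attained. Then for each $\eta$ there is $\varepsilon>0$ such that every $\eta$-quasisymmetric image of $X$ has Hausdorff dimension at least $Q+\varepsilon$.
\end{thm}

Both theorems are false without (S2); see Example \ref{exm}. What remains true is the following strengthening of Eriksson-Bique's theorem for quasi-self-similar spaces. It needs no connectivity.

\begin{thm}\label{thm:equal}
Let $X$ be a standard space satisfying (S1), and let $Q=\Cdim_{AR}X$. Then every quasisymmetric image of $X$ has positive Hausdorff $Q$-measure. In particular, $\Cdim X=\Cdim_A X=\Cdim_{AR}X$.
\end{thm}

Combining these theorems with \cite{BK:05} and \cite{AE:26}, we obtain the following.

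\begin{cor}\label{cor}
\
\begin{itemize}
\item[(1)] Let $G$ be a non-elementary hyperbolic group with $Q=\Cdim\partial G>1$. If some quasisymmetric image of $\partial G$ has Hausdorff dimension $Q$, then $\partial G$ is quasisymmetric to an Ahlfors $Q$-regular $Q$-Loewner space. If in addition $\partial G$ is a topological $2$-sphere, then $G$ acts properly, cocompactly and isometrically on $\mathbb{H}^3$.
\item[(2)] Let $S$ be the standard Sierpi\'nski carpet and $k\ge2$. Every quasisymmetric image of $S^k$ has Hausdorff dimension strictly greater than $\Cdim S^k$.
\end{itemize}
\end{cor}

Here are the definitions used above. We write $|x-y|$ for distance and $B(x,r)$ for open balls. Given a homeomorphism $\eta$ of $[0,\infty)$, an embedding $f$ is \textit{$\eta$-quasisymmetric} if
\[\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\eta\left(\frac{|x-y|}{|x-z|}\right)\]
whenever $x\ne z$. We may always assume that $\eta(t)\ge t$. A space $X$ is \textit{doubling} if each ball is covered by boundedly many balls of half the radius. It is \textit{uniformly perfect} if there is $c_0>0$ such that each ball $B(x,r)$ with $r\le\diam X$ contains a point $y$ with $|x-y|\ge c_0r$. It is \textit{Ahlfors $Q$-regular} if $\cH^Q(B(x,r))$ is comparable to $r^Q$ for all such balls. Here $\cH^Q$ is Hausdorff measure, and $\cH^Q_\infty$ will denote Hausdorff content.

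One step of our proof uses a stopping condition like that in Romney's construction of graphs of large Hausdorff dimension and conformal dimension $1$ in \cite{Rom:24}, which builds on \cite{Rom:19}. There, a quasisymmetric deformation is encoded by multiplicative weights on a tree of squares. The weights along a random branch are controlled by a biased random walk, and the construction stops when the walk crosses a barrier. With probability at least $1/2$ it never stops, and so the weights decay at a uniform exponential rate on a set of large measure.

In our setting the metric is given, and the weight of a cube is its Hausdorff $Q$-content. The walk records by how much the children of a cube outweigh their parent. If there is no cube below which the weights are nearly additive for many generations, then the walk is biased. The branches that never cross the barrier then carry a measure of dimension greater than $Q$. Thus a space of dimension $Q$ must contain balls that are nearly Ahlfors regular.

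This requires a lower bound for the content at the critical exponent itself, which we prove in Section \ref{sec:content}. The idea used there, of iterating a cover by balls of different sizes, is due to Eriksson-Bique \cite{EB:24} and extends the submultiplicativity of modulus in Bourdon--Kleiner \cite{BK:13}. Section \ref{sec:walk} contains the random walk argument. Blowing up the balls found there gives good metrics on the sets $U_i$, and in Section \ref{sec:glue} we glue them together. The theorems are deduced in Section \ref{sec:proof}.

We end the introduction with some comments on related work and on the hypotheses.

\begin{rem}
The bi-Lipschitz analogues of (S1) and (S2) are the conditions of McLaughlin \cite{McL:87} and Falconer \cite{Fal:89}, under which the Hausdorff measure of $X$ itself is positive and finite. Passing to a blow-up to gain regularity is in the spirit of Furstenberg \cite{Fur:08}. For $Q=1$, dimension gaps for connected sets that are far from being segments are due to Bishop--Jones \cite{BJ:97} and Azzam \cite{Azz:15}; see also Bishop--Tyson \cite{BT:01}. Theorem \ref{thm:main} shows that the two attainment problems for the Sierpi\'nski carpet are the same problem, and likewise for the Menger sponge. We do not decide either of them here.
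\end{rem}

\begin{exm}\label{exm}
Let $X\subset\mathbb{R}^2$ be the union of the base $[0,1]\times\{0\}$ and the segments $\{j2^{-n}\}\times[0,2^{-n}]$, where $n\ge1$ and $0<j<2^n$ is odd. This is a standard space with $\dim_HX=\Cdim X=1$, so it attains $\Cdim X$.

The space satisfies (S1). A small ball of radius $r$ centered at height at least $4r$ lies in a single vertical segment. Any other small ball lies in a window $((j-1)\ell,(j+1)\ell)\times[0,\ell]$, where $j\in\mathbb{Z}$ and $\ell\in[8r,16r)$ is a power of $2$. The similarity taking this window to $(0,1)\times[0,1/2]$ maps the ball into $X$.

However, $X$ is not quasisymmetric to an Ahlfors $1$-regular space. The base is porous in $X$, so its image in such a space would be porous. By the Lebesgue density theorem that image would have zero length, which is impossible for a nondegenerate continuum.
\end{exm}

In this example, a regular set of the right dimension is still present as a subset. This suggests the following.

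\begin{ques}
Suppose that a standard space $X$ satisfies (S1) and attains $Q=\Cdim X$. Must $X$ contain a compact subset of conformal dimension $Q$ that is quasisymmetric to an Ahlfors $Q$-regular space?
\end{ques}

\section{Bounding the Hausdorff content}\label{sec:content}

We use the basic properties of quasisymmetric maps in \cite[Chapters 10--11]{Hei:01}. Inverses and compositions are quasisymmetric, and doubling and uniform perfectness are preserved, all quantitatively. If $f$ is $\eta$-quasisymmetric and $A\subset A'$ are bounded sets of positive diameter, then $f(A')$ is bounded and
\begin{equation}\label{eq:diam}
\frac{1}{2\eta(\diam A'/\diam A)}\le\frac{\diam f(A)}{\diam f(A')}\le\eta\left(\frac{2\diam A}{\diam A'}\right).
\end{equation}

\begin{lemm}\label{lemm:invariance}
Let $X$ be standard and let $f\colon X\to Y$ be an $\eta$-quasisymmetric homeomorphism. If $X$ satisfies (S1), then so does $Y$. If $X$ satisfies (S2), then so does $Y$, with the sets $f(U_i)$. The new control function and constant depend only on $X$ and $\eta$.
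\end{lemm}

\begin{proof}
Let $B'=B(f(x),r)$ with $r\le\diam Y$, and let $A=f^{-1}(B')$. If $2\diam A\le\diam X$, let $\varphi$ be the embedding given by (S1) for the ball $B(x,2\diam A)\supset A$. Otherwise let $\varphi$ be the identity. By \eqref{eq:diam}, the image of $B'$ under $f\circ\varphi\circ f^{-1}$ has diameter comparable to $\diam Y$. This gives (S1).

For (S2), use uniform perfectness of $Y$ to choose $x'\in X$ with $cr\le|f(x)-f(x')|\le r/(2\eta(1))$, and put $s=|x-x'|$. Then $f(B(x,s))\subset B'$. Let $\psi_i\colon U_i\to B(x,s)$ be given by (S2). Applying \eqref{eq:diam} to $\psi_i(U_i)\subset B(x,s)\cup\{x'\}$ shows that the image of $f\circ\psi_i\circ f^{-1}$ has diameter comparable to $r$. Finally, \eqref{eq:diam} for $f^{-1}$ shows that every ball in $Y$ of sufficiently small radius relative to $\diam Y$ lies in some $f(U_i)$.
\end{proof}

We next recall how $\Cdim_{AR}$ is detected by discrete modulus. Fix $p>0$ and $\lambda\ge1$. Consider a ball $B=B(x,r)$ with $r\le\diam X$, a number $\varepsilon>0$, and an $\varepsilon r$-separated set $N\subset X$. A \textit{chain} is a finite sequence in $N$ whose consecutive terms are at distance at most $\lambda\varepsilon r$. A weight $w\colon N\to[0,\infty)$ is \textit{admissible for $B$} if $\sum_{v\in\gamma}w(v)\ge1$ for every chain $\gamma\subset B$ with $\diam\gamma\ge r/10$. Each point of $\gamma$ is counted once in this sum. Let
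\[M_{p,\lambda}(\varepsilon)=\sup_{B,N}\ \min\Big\{\sum_{v\in N}w(v)^p: w\text{ is admissible for }B\Big\}.\]

\begin{thm}[Carrasco Piaggio \cite{CP:13}; see also \cite{Mur:23}]\label{thm:CP}
Let $X$ be standard and $p>0$. If $M_{p,\lambda}(\varepsilon)\to0$ as $\varepsilon\to0$ for every $\lambda\ge1$, then $\Cdim_{AR}X\le p$.
\end{thm}

The theorem in \cite{CP:13} identifies $\Cdim_{AR}X$ with the critical exponent for the modulus of chains joining a ball $B(x,R)$ to the complement of $B(x,2R)$. At fine resolution, each such chain has a subchain as above in $B(x,3R/2)$. This gives the stated form.

The following is the main result of this section.

\begin{prop}\label{prop:content}
Let $X$ be a standard space satisfying (S1), with $Q=\Cdim_{AR}X>0$. Let $U_1,\dots,U_m\subset X$ be such that every ball of radius $\delta\diam X$ lies in one of them. Suppose that $W$ is a compact metric space and that $\psi_i\colon U_i\to W$ are $\eta_0$-quasisymmetric embeddings with $\diam\psi_i(U_i)\ge\delta$. Then $\cH^Q_\infty(W)\ge\kappa$, where $\kappa>0$ depends only on $\eta_0$, $\delta$, $m$ and $Q$.
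\end{prop}

\begin{proof}
Assume that $\diam X=1$. Choose a control function $\theta$ that works for every composition of two $\eta_0$-quasisymmetric maps and for its inverse. Set
\[\delta_1=\frac{\delta}{2\eta_0(20)},\quad \delta_2=\frac{\delta_1}{4},\quad \delta_3=\frac{\delta}{2\eta_0(1/\delta_2)},\quad H=\theta(2),\quad \Lambda=3+4\theta(2H).\]
Choose $\kappa\in(0,1)$ so small that
\begin{equation}\label{eq:kappa}
2\Lambda\kappa^{1/Q}<\delta_3,\qquad 4H\theta(8\kappa^{1/Q}/\delta_3)\le\tfrac12,\qquad m\kappa(7\Lambda/\delta_3)^Q\le\tfrac12.
\end{equation}
Suppose that $\cH^Q_\infty(W)<\kappa$. By compactness, $W$ is covered by finitely many open balls $D_j$ whose radii satisfy $\sum_jt_j^Q<\kappa$. Since the sum is finite, there is $p\in(0,Q)$ with $\sum_jt_j^p<\kappa$. We will show that $M(\varepsilon)=M_{p,\lambda}(\varepsilon)\to0$ for each $\lambda$, contradicting Theorem \ref{thm:CP}. Put $t_*=\min_jt_j$.

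\textit{Step 1: transferring the cover to a ball.} Let $B=B(x,r)$ with $r\le1$. We may assume that $\diam B\ge r/10$, since otherwise the zero weight is admissible. Let $\varphi\colon B\to X$ be given by (S1), and put $V_i=\varphi^{-1}(U_i)$ and $g_i=\psi_i\circ\varphi\colon V_i\to W$. By \eqref{eq:diam}, we have $|\varphi(a)-\varphi(b)|\le\eta_0(20|a-b|/r)$, and each $\psi_i$ is uniformly continuous. Hence there is $\sigma\in(0,1/2)$, independent of $B$, such that
\begin{equation}\label{eq:sigma}
|a-b|<\sigma r\quad\Longrightarrow\quad|\varphi(a)-\varphi(b)|<\delta_2\ \text{ and }\ |g_i(a)-g_i(b)|<t_*,
\end{equation}
wherever these expressions are defined.

Call $(i,j)$ \textit{active} if $\diam g_i(V_i)\ge\delta_3$ and there are $a,c\in V_i$ with $g_i(a)\in D_j$ and $g_i(c)\in3D_j\setminus2D_j$. For each active pair, fix such points and set
\[s_{ij}=2H|a-c|,\qquad B_{ij}=B(a,s_{ij}).\]
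Since $t_j\le|g_i(a)-g_i(c)|\le4t_j$, the quasisymmetry of $g_i^{-1}$ and of $g_i$ gives
\begin{equation}\label{eq:inclusions}
g_i^{-1}(D_j)\subset\{b:|a-b|\le s_{ij}/2\},\qquad g_i(V_i\cap B_{ij})\subset\Lambda D_j.
\end{equation}
By \eqref{eq:sigma} we have $|a-c|\ge\sigma r$. By \eqref{eq:diam} for $g_i^{-1}$ we have $|a-c|\le2r\theta(8t_j/\delta_3)$. Thus \eqref{eq:kappa} gives
\begin{equation}\label{eq:radii}
\sigma r\le s_{ij}\le r/2.
\end{equation}

\textit{Step 2: an admissible weight.} Let $\varepsilon<\varepsilon_0=\sigma/(10\lambda)$ and let $N$ be $\varepsilon r$-separated. For each active pair, let $w_{ij}$ be an optimal weight on $N$ for the ball $B_{ij}$, with parameter $\varepsilon r/s_{ij}$. This parameter gives the same notion of chain. We claim that
\[w=\max_{(i,j)\text{ active}}\frac{7\Lambda t_j}{\delta_3}\,w_{ij}\]
is admissible for $B$, where an empty maximum is zero.

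Let $\gamma\subset B$ be a chain with $\diam\gamma\ge r/10$. By \eqref{eq:diam}, $\diam\varphi(\gamma)\ge\delta_1$. Follow $\gamma$ until its image under $\varphi$ is first at distance at least $\delta_2$ from its starting point, and call this subchain $\gamma'$. By \eqref{eq:sigma}, $\varphi(\gamma')$ lies in a ball of radius $2\delta_2\le\delta$. Hence $\gamma'\subset V_i$ for some $i$, and \eqref{eq:diam} gives $\diam g_i(\gamma')\ge\delta_3$. The steps of $g_i(\gamma')$ are shorter than $t_*$.

Let $J$ be the set of $j$ for which $D_j$ meets $g_i(\gamma')$, and let $j\in J$. By \eqref{eq:kappa}, $g_i(\gamma')$ is not contained in $\Lambda D_j$. It therefore has a point in $3D_j\setminus2D_j$, so $(i,j)$ is active. By \eqref{eq:inclusions}, $\gamma'$ has a point within $s_{ij}/2$ of the center of $B_{ij}$ and a point outside $B_{ij}$. Its steps are at most $s_{ij}/10$ by \eqref{eq:radii}. So it has a subchain $\gamma_j\subset B_{ij}$ with $\diam\gamma_j\ge s_{ij}/10$.

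By the covering lemma for finite families, there is $J'\subset J$ such that the balls $\Lambda D_j$, $j\in J'$, are disjoint and the balls $3\Lambda D_j$, $j\in J'$, cover $g_i(\gamma')$. As the steps of $g_i(\gamma')$ are shorter than $t_*$,
\[\delta_3\le\diam g_i(\gamma')\le\sum_{j\in J'}(6\Lambda t_j+t_*)\le7\Lambda\sum_{j\in J'}t_j.\]
The chains $\gamma_j$, $j\in J'$, are disjoint by \eqref{eq:inclusions}. Hence $\sum_{v\in\gamma}w(v)\ge\sum_{j\in J'}7\Lambda t_j/\delta_3\ge1$, as claimed.

\textit{Step 3: iteration.} Bound the maximum defining $w^p$ by the sum. Using $\sum_j t_j^p<\kappa$, \eqref{eq:kappa} and \eqref{eq:radii}, we obtain
\[M(\varepsilon)\le\tfrac12\sup\{M(\varepsilon'):2\varepsilon\le\varepsilon'\le\varepsilon/\sigma\}\qquad(0<\varepsilon<\varepsilon_0).\]
By doubling, $M$ is bounded on $[\varepsilon_0,\infty)$. By induction on $k$, the same bound holds on $[2^{-k}\varepsilon_0,\infty)$. Thus $\limsup_{\varepsilon\to0}M(\varepsilon)$ is finite and at most half of itself, so it is zero.
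\end{proof}

Suppose now that $X$ also satisfies (S2). Take $W$ to be the closed ball of radius $r/2$ about $x$, with the metric multiplied by $2/r$. We obtain
\begin{equation}\label{eq:content}
\cH^Q_\infty(B(x,r))\ge c_1r^Q\qquad(x\in X,\ 0<r\le\diam X),
\end{equation}
where $c_1>0$ depends only on $\eta_0$, $\delta$, $m$ and $Q$.

\section{Finding an almost regular ball}\label{sec:walk}

We express upper regularity in a form that passes easily to subsets and limits. For a finite set $F$ with at least two points and $z\in F$, let $s_F(z)=\dist(z,F\setminus\{z\})$. The \textit{packing inequality} for $F$, with constant $C_1$, is
\begin{equation}\label{eq:packing}
\sum_{z\in F}s_F(z)^Q\le C_1(\diam F)^Q.
\end{equation}

\begin{prop}\label{prop:walk}
Let $Q>0$, and let $Y$ be a compact doubling space of diameter $1$ satisfying \eqref{eq:content}. There is a constant $C_1$, and for each $\tau\in(0,1)$ there is $\varepsilon>0$, with the following property. If $\dim_HY<Q+\varepsilon$, then $Y$ contains a ball $B(y,R)$, $R\le1$, in which every $\tau R$-separated set with at least two points satisfies \eqref{eq:packing}. The constant $C_1$ depends only on $Q$, $c_1$ and the doubling constant, and $\varepsilon$ depends only on these and $\tau$.
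\end{prop}

The proof occupies the rest of this section. Implicit constants depend only on $Q$, $c_1$ and the doubling constant.

Let $b=1/7$. By \cite[Theorem 2.1]{KRS:12}, there are nested Borel partitions $\cD_0=\{Y\},\cD_1,\cD_2,\dots$ of $Y$ such that each \textit{cube} $K\in\cD_n$ has a point $z_K$ with
\[B(z_K,b^n/3)\subset K\subset B(z_K,2b^n).\]
We regard the generation as part of the data of a cube. By doubling, the closures of only boundedly many cubes of $\cD_n$ meet a given set of diameter $\lesssim b^n$. In particular, each cube has boundedly many children.

Give each cube the weight $\rho(K)=\cH^Q_\infty(K)$. By \eqref{eq:content}, we have $\rho(K)\asymp b^{nQ}$ for $K\in\cD_n$. Define
\[\Delta(K)=\log\Big(\frac{1}{\rho(K)}\sum_{K'\text{ child of }K}\rho(K')\Big).\]
Since content is subadditive, $\Delta(K)\ge0$.

We choose a random branch $Y=K_0\supset K_1\supset\cdots$ by moving from $K$ to its child $K'$ with probability $e^{-\Delta(K)}\rho(K')/\rho(K)$. These probabilities sum to $1$ and are bounded below by a constant $p_0>0$. Our random walk is
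\[Z_n=\Delta(K_0)+\dots+\Delta(K_{n-1}),\qquad Z_0=0.\]
The value of $Z_n$ is determined by $K_n$. For $K\in\cD_n$, multiplying the transition probabilities gives
\begin{equation}\label{eq:prob}
\mathbb{P}(K_n=K)=e^{-Z_n(K)}\rho(K)/\rho(Y).
\end{equation}

Fix the least $L\in\mathbb{N}$ with $4b^L<\tau/3$. Call $K\in\cD_n$ \textit{flat} if $Z_{n+L}-Z_n\le1$ on every branch through $K$. Proposition \ref{prop:walk} follows at once from the next two lemmas.

\begin{lemm}\label{lemm:barrier}
Let $q=p_0^L$ and $\varepsilon=q/(2L\log7)$. If no cube is flat, then $\dim_HY\ge Q+\varepsilon$.
\end{lemm}

\begin{proof}
Given $K_0,\dots,K_n$, the increment $Z_{n+L}-Z_n$ is nonnegative, and it exceeds $1$ with probability at least $q$. Hence
\[\mathbb{E}\big[e^{-(Z_{n+L}-Z_n)}\mid K_0,\dots,K_n\big]\le1-q(1-e^{-1})\le e^{-q/2}.\]
Thus $\exp(qk/2-Z_{kL})$, $k\ge0$, is a nonnegative supermartingale that starts at $1$. We impose the following rule.
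\[\textit{Stopping condition:}\quad\text{stop at the first $k$ for which } Z_{kL}<qk/2-\log2.\]
By the maximal inequality for nonnegative supermartingales, the branch is never stopped with probability at least $1/2$.

The closures of the cubes $K_n$ shrink to a point $\xi\in Y$. For Borel sets $A\subset Y$, define
\[\nu(A)=\mathbb{P}(\xi\in A\text{ and the branch is never stopped}).\]
Then $\nu(Y)\ge1/2$. Suppose that $\diam A\le b^{kL}$. If $\xi\in A$, then $K_{kL}$ is one of boundedly many cubes. By \eqref{eq:prob}, each of these that lies on an unstopped branch has probability $\lesssim e^{-qk/2}b^{kLQ}=b^{kL(Q+\varepsilon)}$. Choosing $k$ as large as possible, or letting $k\to\infty$ if $\diam A=0$, we get
\[\nu(A)\lesssim(b^{-L}\diam A)^{Q+\varepsilon}.\]
The mass distribution principle gives $\dim_HY\ge Q+\varepsilon$.
\end{proof}

\begin{lemm}\label{lemm:flat}
Let $K\in\cD_n$ be flat and let $R=b^n/3$. Every $\tau R$-separated set $F\subset B(z_K,R)$ with at least two points satisfies \eqref{eq:packing}, with a constant independent of $\tau$.
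\end{lemm}

\begin{proof}
For a cube $P\subset K$ of generation between $n$ and $n+L$, let $\mu(P)$ be the total weight of its descendants in $\cD_{n+L}$. Then $\mu$ is additive. If $P\in\cD_k$, then \eqref{eq:prob} gives $\mu(P)=\rho(P)\,\mathbb{E}[e^{Z_{n+L}-Z_k}\mid K_k=P]$. By flatness,
\[\rho(P)\le\mu(P)\le e\rho(P).\]

For $\tau R\le s\le2R$, let $k(s)$ be the least integer with $4b^{k(s)}<s$. Then $n<k(s)\le n+L$ and $b^{k(s)}\asymp s$. For $z\in F$, let $P_z$ be the cube of generation $k(s_F(z))$ containing $z$. Since $\diam P_z<s_F(z)$, it contains no other point of $F$. Cubes are nested or disjoint, so the cubes $P_z$ are pairwise disjoint. Each is a descendant of, or equal to, one of the boundedly many cubes $P$ of generation $k(\diam F)$ that meet $F$. All these cubes lie in $K$. Therefore
\[\sum_{z\in F}s_F(z)^Q\lesssim\sum_{z\in F}\mu(P_z)\le\sum_P\mu(P)\lesssim(\diam F)^Q.\qedhere\]
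\end{proof}

\section{Gluing the local metrics}\label{sec:glue}

Proposition \ref{prop:walk} will give a good metric on each set $U_i$ in (S2). These metrics need not be comparable on overlaps. They are H\"older equivalent, however, and this allows us to combine them by using a high power of a cutoff function. We say that a metric is \textit{quasisymmetric to} another if the identity map is quasisymmetric.

\begin{prop}\label{prop:glue}
Let $Q>0$, and let $X$ be a standard space with an open cover $U_1,\dots,U_m$. Suppose that each $U_i$ carries a metric $d_i$, quasisymmetric to the original one, in which all finite sets with at least two points satisfy \eqref{eq:packing}. Then there is a metric $d$ on $X$, quasisymmetric to the original one, in which every ball of radius $s$ has Hausdorff $Q$-measure at most $Cs^Q$.
\end{prop}

\begin{proof}
Assume that $\diam X=1$. In this proof, implicit constants may depend on $X$, $Q$ and the metrics $d_i$. Let $\eta$ be a common control function for the $d_i$. Choose $r_0\in(0,1)$ so that the sets
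\[E_i=\{x:B(x,4r_0)\subset U_i\}\]
cover $X$, and discard each index for which $E_i$ is empty. By \eqref{eq:diam}, each $d_i$ is bounded. After rescaling $d_i$, we may also assume that $d_i(x,y)\ge1$ whenever $x,y\in U_i$ and $|x-y|\ge r_0$.

Define $\chi_i=(1-\dist_{d_i}(\cdot,E_i))_+$ on $U_i$, and $\chi_i=0$ elsewhere. If $\chi_i(y)>0$, then $B(y,3r_0)\subset U_i$. So, with $I(x)=\{i:B(x,2r_0)\subset U_i\}$, we have
\begin{equation}\label{eq:support}
y\in B(x,r_0)\text{ and }\chi_i(y)>0\quad\Longrightarrow\quad i\in I(x).
\end{equation}
For every $x$ there is an index $j(x)\in I(x)$ with $\chi_{j(x)}(x)=1$.

\textit{Step 1: the intended size of a ball.} For $i\in I(x)$ and $0<r\le r_0$, put
\[e_i(x,r)=\sup\{d_i(x,y):y\in B(x,r)\}.\]
Uniform perfectness and quasisymmetry give
\begin{equation}\label{eq:ei}
e_i(x,s)\le\eta\Big(\frac{s}{c_0r}\Big)e_i(x,r),\qquad d_i(x,y)\asymp e_i(x,|x-y|)
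\end{equation}
whenever $r$, $s$ and $|x-y|$ lie in $(0,r_0]$. Also $e_i(x,r_0)\asymp1$ by \eqref{eq:diam}. Choose $a\in(0,1)$ with $\eta(a/c_0)\le1/2$, and iterate \eqref{eq:ei} in both directions along the radii $a^kr_0$. This gives $\alpha,\beta>0$ such that
\begin{equation}\label{eq:holder}
r^\beta\lesssim e_i(x,r)\lesssim r^\alpha.
\end{equation}
Fix $n\in\mathbb{N}$ with $\alpha(n+1)\ge\beta$, and define
\[D(x,r)=\sum_{i\in I(x)}\chi_i(x)^ne_i(x,r)\qquad(0<r\le r_0).\]
The term with $i=j(x)$ shows that $D(x,r)\gtrsim r^\beta\gtrsim e_i(x,r)^{n+1}$ for every $i\in I(x)$. Hence
\begin{equation}\label{eq:absorb}
\sum_{i\in I(x)}\big(\chi_i(x)+e_i(x,r)\big)^ne_i(x,r)\lesssim D(x,r).
\end{equation}
For $r>r_0$, put $D(x,r)=D(x,r_0)\asymp1$. By \eqref{eq:ei},
\begin{equation}\label{eq:D}
D(x,s)\le\eta\Big(\frac{2s}{c_0r_0r}\Big)D(x,r)\qquad(0<r,s\le2).
\end{equation}

\textit{Step 2: the metric.} For $z\in U_i$, define
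\[u_{i,z}(x)=\chi_i(z)^n\big(\tfrac12\chi_i(z)-d_i(x,z)\big)_+\quad\text{for }x\in U_i,\]
and $u_{i,z}=0$ outside $U_i$. Let $d(x,y)=\sup_{i,z}|u_{i,z}(x)-u_{i,z}(y)|$. This is a pseudometric bounded by $1/2$. We claim that
\begin{equation}\label{eq:compare}
d(x,y)\asymp D(x,|x-y|)\qquad(x\ne y).
\end{equation}
Let $r=|x-y|$ and $j=j(x)$. If $r\ge r_0$, then $u_{j,x}(x)=1/2$ and $u_{j,x}(y)=0$, which proves the claim. So let $r<r_0$.

For the upper bound, suppose that $u_{i,z}$ is nonzero at a point $v\in\{x,y\}$. Since $\chi_i$ is $1$-Lipschitz for $d_i$, we have $\chi_i(v)\ge\chi_i(z)/2>0$. Thus $i\in I(x)$ by \eqref{eq:support}, and
\[|u_{i,z}(x)-u_{i,z}(y)|\le\chi_i(z)^nd_i(x,y)\le2^n\big(\chi_i(x)+d_i(x,y)\big)^nd_i(x,y).\]
This is $\lesssim D(x,r)$ by \eqref{eq:ei} and \eqref{eq:absorb}.

For the lower bound, take $z=x$. For each $i\in I(x)$ this gives
\[d(x,y)\ge\chi_i(x)^n\min\{d_i(x,y),\chi_i(x)/2\}.\]
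With $i=j$, we get $d(x,y)\gtrsim r^\beta$. For a general $i\in I(x)$, if $d_i(x,y)\le\chi_i(x)/2$, then $\chi_i(x)^nd_i(x,y)\le d(x,y)$. Otherwise,
\[\chi_i(x)^nd_i(x,y)\le2^nd_i(x,y)^{n+1}\lesssim r^\beta\lesssim d(x,y).\]
Summing over $i$ proves \eqref{eq:compare}. By \eqref{eq:D} and \eqref{eq:compare}, $d$ is a metric quasisymmetric to the original one.

\textit{Step 3: the measure.} Let $r\le r_0$. Let $F$ be a maximal $t$-separated subset of $B(x,r)$ in the original metric, where $t<r$ is so small that $F$ has at least two points. The balls $B(z,t)$, $z\in F$, cover $B(x,r)$. Their $d$-diameters are $\lesssim D(z,t)\lesssim t^\alpha$.

Suppose that $z\in F$ and $\chi_i(z)>0$. Then $i\in I(x)$ by \eqref{eq:support}, so $F\subset U_i$ and $\chi_i(z)\le\chi_i(x)+e_i(x,r)$. Every other point of $F$ is at distance at least $t$ from $z$, and therefore
\[e_i(z,t)\le\eta(1)\dist_{d_i}(z,F\setminus\{z\}).\]
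The $d_i$-diameter of $F$ is at most $2e_i(x,r)$. The packing inequality for $d_i$, followed by \eqref{eq:absorb}, now gives
\[\sum_{z\in F}D(z,t)^Q\lesssim\sum_{i\in I(x)}\big(\chi_i(x)+e_i(x,r)\big)^{nQ}e_i(x,r)^Q\lesssim D(x,r)^Q.\]
Let $\cH^Q_d$ denote Hausdorff measure for $d$. Letting $t\to0$, we obtain $\cH^Q_d(B(x,r))\lesssim D(x,r)^Q$. In particular $\cH^Q_d(X)<\infty$, so the same bound holds for all $r>0$.

Finally, let $A$ be the $d$-ball of radius $s$ about $x$. Choose $y\in A$ with $|x-y|>\frac12\sup_{v\in A}|x-v|$. Then $A\subset B(x,2|x-y|)$, and \eqref{eq:D} and \eqref{eq:compare} give
\[\cH^Q_d(A)\lesssim D(x,2|x-y|)^Q\lesssim d(x,y)^Q\le s^Q.\qedhere\]
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:equal}}
There is nothing to prove if $Q=0$. Otherwise, let $Y$ be a quasisymmetric image of $X$, scaled to have diameter $1$. It is standard, it satisfies (S1) by Lemma \ref{lemm:invariance}, and $\Cdim_{AR}Y=Q$. Apply Proposition \ref{prop:content} to $Y$, with $m=1$, $U_1=W=Y$ and $\psi_1$ the identity. This gives $\cH^Q(Y)>0$. Hence $\Cdim X\ge Q$, and the three dimensions agree.

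\subsection{Proof of Theorem \ref{thm:gap}}
Suppose that there are $\eta$-quasisymmetric homeomorphisms $f_k\colon X\to Y_k$ with $\dim_HY_k<Q+1/k$. We show that $X$ is quasisymmetric to an Ahlfors $Q$-regular space.

Scale each $Y_k$ to have diameter $1$. The spaces $Y_k$ are uniformly doubling. By Lemma \ref{lemm:invariance}, they satisfy (S1) and (S2), and hence \eqref{eq:content}, with constants independent of $k$. We apply Proposition \ref{prop:walk}. After passing to a subsequence and relabeling, $Y_k$ contains a ball $B_k$ of radius $R_k\le1$ whose $(R_k/k)$-separated subsets satisfy \eqref{eq:packing}. The constant $C_1$ does not depend on $k$.

Compose $f_k$ with the embeddings given by (S2) for $Y_k$. We obtain $\eta'$-quasisymmetric embeddings $g_{k,i}\colon U_i\to B_k$ with
\[\delta'R_k\le\diam g_{k,i}(U_i)\le2R_k,\]
where $\eta'$ and $\delta'>0$ do not depend on $k$. Define a metric on $U_i$ by
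\[d_{k,i}(x,y)=|g_{k,i}(x)-g_{k,i}(y)|/R_k.\]
For fixed $x\ne y$, these numbers lie in a compact subset of $(0,\infty)$, by \eqref{eq:diam}. Let $d_i(x,y)$ be their limit along a fixed nonprincipal ultrafilter on $\mathbb{N}$. Then $d_i$ is a metric on $U_i$ that is $\eta'$-quasisymmetric to the original one. Each finite set $F\subset U_i$ is $(1/k)$-separated for $d_{k,i}$ once $k$ is large. So, if $F$ has at least two points, it satisfies \eqref{eq:packing} for $d_{k,i}$, and hence for $d_i$.

Proposition \ref{prop:glue} now gives a metric $d$ on $X$, quasisymmetric to the original one, that satisfies the upper bound in the definition of Ahlfors $Q$-regularity. By Lemma \ref{lemm:invariance}, the space $(X,d)$ satisfies (S1) and (S2). So \eqref{eq:content} gives the lower bound, and $(X,d)$ is Ahlfors $Q$-regular.

\subsection{Proof of Theorem \ref{thm:main}}
Let $s=\dim_HX$ and $Q=\Cdim_{AR}X$. By Theorem \ref{thm:equal}, $s\ge Q$. Also $s>0$, as holds for every compact uniformly perfect space with more than one point.

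If $s>Q$, choose an Ahlfors $p$-regular metric $d$ on $X$ that is quasisymmetric to the original one, with $0<p<s$. Then $d^{p/s}$ is an Ahlfors $s$-regular metric quasisymmetric to $d$. If $s=Q$, then the identity map violates the conclusion of Theorem \ref{thm:gap}, so $\Cdim_{AR}X$ is attained. This proves the first assertion.

For the second, recall that all three dimensions equal $Q$. An Ahlfors $Q$-regular image of $X$ has Assouad dimension $Q$. An image of Assouad dimension $Q$ has Hausdorff dimension $Q$, by Theorem \ref{thm:equal}. Finally, an image of Hausdorff dimension $Q$ satisfies (S1) and (S2), so by the first assertion it is quasisymmetric to an Ahlfors $Q$-regular space.

\subsection{Proof of Corollary \ref{cor}}
We first check the examples listed in the introduction.

\begin{lemm}\label{lemm:examples}
The following spaces are standard and satisfy (S1) and (S2):
\begin{itemize}
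\item[(1)] the attractor $X\subset[0,1]^d$ of the maps $x\mapsto(x+a)/M$, $a\in A$, where $M\ge2$ is an integer and $A\subset\{0,\dots,M-1\}^d$ has at least two elements;
\item[(2)] the boundary of a non-elementary hyperbolic group with a visual metric, and the Julia set of a hyperbolic rational map.
\end{itemize}
\end{lemm}

\begin{proof}
All these spaces are known to be compact and Ahlfors regular of positive dimension, so they are standard.

(1) Every ball contains a similar copy of $X$ of comparable size, which gives (S2) with $m=1$. A ball of radius $r\in(M^{-n-1},M^{-n}]$ lies in the union of one piece of generation $n$ and the pieces in the adjacent cubes. Up to translation and scaling there are only finitely many such unions, so each of them already occurs by some fixed generation. This gives (S1) for $r\le1$. For larger balls, use the inclusion map.

(2) We use the conformal elevator principle. It provides constants $L,c>0$ such that each ball $B(x,r)$, $r\le\diam X$, has an embedding $g$ into $X$ with
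\[\frac{|y-z|}{Lr}\le|g(y)-g(z)|\le\frac{L|y-z|}{r},\qquad g(B(x,r))\supset B(g(x),c).\]
For a group boundary, $g$ is a group element; see \cite{Hai:09} and \cite[Section 3]{BK:13}. For a Julia set, $g$ is an iterate, and the estimates follow from Koebe's distortion theorem. This gives (S1).

For (S2), fix a finite $(c/2)$-net $\{z_l\}$. Each $\xi\in X$ has an open neighborhood $U_\xi$ that admits bi-Lipschitz embeddings $h_{\xi,l}\colon U_\xi\to B(z_l,c/2)$ for all $l$. Indeed, for groups, every orbit is dense and every element is bi-Lipschitz. For Julia sets, the iterated preimages of $\xi$ are dense and there are no critical points in $X$, so we can use inverse branches. Choose a finite subcover of $\{U_\xi\}$. Given $B(x,r)$ and $g$ as above, pick $l$ with $B(z_l,c/2)\subset B(g(x),c)$. The maps $g^{-1}\circ h_{\xi,l}$ are the required embeddings.
\end{proof}

In part (1) of the corollary, Lemma \ref{lemm:examples} and Theorems \ref{thm:main} and \ref{thm:equal} show that $Q=\Cdim_{AR}\partial G$ and that this dimension is attained. Bonk--Kleiner \cite[Theorems 1.1 and 1.3]{BK:05} prove that, in this situation, an Ahlfors $Q$-regular space quasisymmetric to $\partial G$ is $Q$-Loewner, and that $G$ acts properly, cocompactly and isometrically on $\mathbb{H}^3$ when $\partial G$ is a $2$-sphere.

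For part (2), the set $S^k\subset[0,1]^{2k}$ is of the form in Lemma \ref{lemm:examples}(1). By \cite[Theorem 1.1]{AE:26}, it does not attain its Ahlfors regular conformal dimension when $k\ge2$. By Theorem \ref{thm:main}, it does not attain $\Cdim S^k$ either.

\end{document}
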